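\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}[thm]{Main theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{keylem}[thm]{Key lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hm}{\mathcal H^{m-2}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vk}{\varkappa}
\newcommand{\q}{\mathfrak q}
\newcommand{\m}{\mathfrak m}
\newcommand{\s}{\mathfrak s}
\newcommand{\rr}{\mathfrak r}
\newcommand{\kk}{\mathfrak k}
\newcommand{\ee}{\mathfrak e}
\newcommand{\hh}{\mathfrak h}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\Hess}{Hess}
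\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Curvature tensor of general Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a measure-valued curvature tensor on every finite-dimensional Alexandrov space, bound its mass independently of volume, and prove that it is weakly continuous under noncollapsing convergence.
\end{abstract}

\section{Introduction}

We extend the convergence theorem of Nina Lebedeva and Anton Petrunin \cite{LP} from Riemannian manifolds to Alexandrov spaces.
Section~\ref{sec:form} explains the terms, and Theorem~\ref{main} is the exact statement.

\begin{mainthm}
Every $m$-dimensional Alexandrov space without boundary has a measure-valued curvature tensor, which is the usual one on any Riemannian open subset.
If such spaces $A_n$ have curvature at least $\kappa$ and converge to a space $A$ of the same dimension, then their tensors weakly converge to the tensor of $A$.

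Moreover, the tensor has sectional curvature at least $\kappa$. If $\kappa=-1$, then its mass in a ball of radius $r\le1$ is at most $C(m)\cdot r^{m-2}$.
\end{mainthm}

In \cite{LP}, the spaces $A_n$ are Riemannian manifolds, and the tensor of $A$ is defined as the limit.
This does not cover, for example, the cone over $\R\mathrm P^2$, and the extension to all Alexandrov spaces is posed there as a problem.
The theorem solves this problem; it also shows that on smoothable spaces the two tensors coincide.

A space with boundary is treated by passing to its doubling.
By the stability theorem \cite{Kap}, doublings of a noncollapsing convergent sequence converge, so the results carry over.
Dimension 2 is classical \cite{AZ}, and we assume $m\ge3$.

\begin{cor}
Every space $A$ as above has a scalar curvature measure $\m\ge m(m-1)\kappa\vol$, which is weakly continuous under noncollapsing convergence.
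In particular, for compact spaces, the total scalar curvature $\m(A)$ is continuous.
\end{cor}

The next statement does not mention the tensor.
Let $A'$ be the set of points with tangent cone $\R^{m-2}\times\Cone(\theta)$, where $\Cone(\theta)$ is the two-dimensional cone of total angle $\theta<2\pi$.

\begin{cor}\label{cor:angle}
If $A$ has curvature at least $-1$, then for any $p\in A$
\[\int_{A'\cap B(p,1)}(2\pi-\theta)\,d\Hm\le C(m).\]
\end{cor}

This proves the codimension-two case of two conjectures of Nan Li and Aaron Naber \cite[Section~1]{LN}.

\paragraph{Remarks.}
For Euclidean polyhedral spaces, the tensor is the Regge curvature.
So, under a lower curvature bound, Regge curvatures converge with no assumption on the shape of simplices; compare \cite{CMS}.
We do not address two other questions in \cite{LP}: whether a lower bound on the tensor implies the corresponding comparison, and whether the boundary of an Alexandrov space is an Alexandrov space.

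\paragraph{Related results.}
For Riemannian manifolds, the mass bound is due to Petrunin \cite{P}.
Li \cite{Li} bounded the integral of scalar curvature by $C(m,\eta)$ for spaces that are smooth outside the boundary and the set of $\eta$-singular points.
He conjectured that every Alexandrov space has a locally finite curvature measure extending that of \cite{LP}.
We obtain such a measure and remove $\eta$ from the bound; we do not study the pointwise description of the absolutely continuous part that he also proposes.
Yin Jiang and Li \cite{JL} proved bi-Lipschitz estimates, and curvature estimates for manifolds, that are linear in the volume deficit; Lemmas~\ref{chart} and \ref{key} are of the same kind.

Andreas Bernig \cite{B} studied scalar curvature of definable Alexandrov spaces.
Nicola Gigli \cite{G} defined a distributional curvature tensor on RCD spaces, and a characterization of Alexandrov spaces in its terms is given in the preprint \cite{O}.
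As pointed out in \cite{LP}, that tensor does not detect the curvature of singularities.

\paragraph{About the proof.}
Near almost regular points, we smooth the metric at a small scale $s$.
The smoothing loses the lower curvature bound, but the error is controlled by the distance $\omega$ from an $s$-ball to a Euclidean one.
Linearizing the comparison inequality shows that, on average, $\omega/s^2$ is in turn controlled by the scalar curvature of the smoothing.
This lets us absorb the errors.
The terms of curvature that are quadratic in Christoffel symbols are dominated by the second symmetric function of the Hessian of one semiconcave function with small gradient, and Bochner's formula shows that they are negligible.
Near the remaining points we apply the Gauss--Bonnet formula to level surfaces with holes.

The dual tensor, the test functions, and the division of $A$ into three parts are taken from \cite{LP}.
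The combination of Bochner's formula with curvature of level sets comes from \cite{P,LP}.
The smoothing is a version of the Reifenberg-type constructions in \cite{CC,F}.
The main theorems of \cite{P,LP} are not used.

\section{Formulations}\label{sec:form}

\subsection{Alexandrov spaces}

From now on, $A$ is a complete $m$-dimensional Alexandrov space without boundary with curvature at least $\kappa$, and $k\ge0$ is a number with $|\kappa|\le k^2$; both are rescaled together with $A$.
Positive constants $C$, $c$ depend only on $m$ unless stated otherwise, and may change from line to line.
The same applies to $\vk(\delta)$, a quantity that tends to $0$ with $\delta$.
We write $|x-y|$ for distance and $\lambda(\varphi)=\int\varphi\,d\lambda$.
A function is $\lambda$-concave if its second derivative along unit-speed geodesics is at most $\lambda$.

Let $\theta(x)$ be $2\pi$ times the volume density at $x$.
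This function is lower semicontinuous, also under noncollapsing convergence.
Set
\[U^\delta=\{\theta>2\pi-\delta\},\qquad S^\delta=A\setminus U^\delta.\]
Let $A^\circ$ be the set of regular points, and $A''=A\setminus(A^\circ\cup A')$.
For $z\in A'$, the singular locus $\R^{m-2}$ of the tangent cone $T_z$ is called its \emph{axis}.

We use the standard theory of strainers and volume convergence \cite{BGP}, the almost everywhere defined Riemannian metric $g$ \cite{OS}, and the fact that noncollapsed limits of spaces without boundary have no boundary \cite{Kap}.
We also need two estimates.
\begin{itemize}
\item[(A)] In any finite-dimensional Alexandrov space, the points that are not $(m-2,\eps)$-strained form a closed set of Hausdorff dimension at most $m-3$ \cite[10.6]{BGP}. In particular, $\Hm(A'')=0$.
\item[(B)] If $k,\rho\le1$, then $S^\delta\cap B(p,100)$ can be covered by $C(m,\delta)\rho^{2-m}$ balls of radius $\rho$. The set $A'$ is countably $(m-2)$-rectifiable.
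\end{itemize}
Here (B) follows from the packing and rectifiability theorems of \cite{LN}, since for some $\eps=\eps(m,\delta)$ no point of $S^\delta$ is $(m-1,\eps)$-strained \cite[12.8]{BGP}.

\begin{obs}\label{density}
Let $\lambda$ be a signed measure such that, locally, $|\lambda|(B(x,r))\le\mathrm{const}\cdot r^{m-2}$.
Then $\lambda|_{A'}=\rho\,\Hm|_{A'}$ for some function $\rho$.
For $\Hm$-almost every $z\in A'$, the measures $r^{2-m}\lambda$ on $(\frac1rA,z)$ converge as $r\to0$ to $\rho(z)\Hm$ on the axis of $T_z$.
\end{obs}

Indeed, $A'\cap S^\delta$ is rectifiable and has locally finite measure.
Its blow-up at almost every point is an $(m-2)$-dimensional normed space \cite{Kir}; it has to be the axis, since the other points of $T_z$ are regular.
The rest of $\lambda$ has zero $(m-2)$-density at almost all points of this set, and Lebesgue's theorem finishes the argument.

Likewise, a Lipschitz map $u\colon A\to\R^{m-2}$ has a differential along $A'$ almost everywhere; it is a linear map on the axis.
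Denote its determinant by $Ju$.
The product $Ju\cdot Jv$ does not depend on orientation.

\subsection{Test functions}

Let $\widetilde\dist_{p,r}$ be the average of $\dist_x$ over $x\in B(p,r)$.
A \emph{test function} is a compactly supported $C^2$-function of finitely many such averages.
If $A_n\to A$ without collapse, then a test function can be \emph{lifted} to $A_n$ by choosing points $p_n\to p$.
A \emph{measure-valued tensor} is a multilinear map from arrays of test functions to signed Radon measures that satisfies the chain rule in each argument.

A Lipschitz map $u$ is \emph{$\eps$-affine} if $(u\circ\gamma)'$ has essential oscillation at most $\eps$ along every unit-speed geodesic $\gamma$ in its domain.
It is \emph{tame} if, for any $\eps>0$, it is $\eps$-affine in a neighborhood of each regular point.
For instance, $C^1$-functions on a Riemannian manifold are tame.

Let $f_n\colon A_n\to\R$ be locally uniformly Lipschitz functions converging to a test function $f$.
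The convergence is called \emph{$C^1$-delta} if for any $p\in A$ and $\eps>0$ there is $\delta>0$ with the following property.
Suppose geodesics $[x_na_n]$ with initial directions $V_n$ converge to a geodesic $[pa]$ whose direction $V$ makes an angle greater than $\pi-\delta$ with some direction at $p$.
Then $\limsup|V_nf_n-Vf|<\eps$, provided these derivatives exist; the same is required for subsequences.
For locally uniformly Lipschitz functions, the convergence of the same name in \cite{LP} implies ours.

\begin{lem}\label{test}
Lifts of a test function $C^1$-delta converge to it.
If $f_n$ $C^1$-delta converges and $p_n\to p\in A^\circ$, then for any $\eps>0$ there is $r>0$ such that $f_n$ is $\eps$-affine on $B(p_n,r)$ for large $n$.
In particular, test functions are tame.
\end{lem}

\begin{proof}
The first statement is proved as in \cite{LP}.
By the chain rule, we can assume that $f$ is an averaged distance.
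Semiconcavity gives $\liminf V_nf_n\ge Vf$.
Take a geodesic direction $W$ with $\measuredangle(V,W)>\pi-\delta$, and lift it to $W_n$.
Then $\liminf W_nf_n\ge Wf$, and $\measuredangle(V_n,W_n)>\pi-\delta$ for large $n$.
The first variation formula gives $|Vf+Wf|\le\delta$ and $|V_nf_n+W_nf_n|\le\delta$.
Hence $\limsup V_nf_n\le Vf+2\delta$.

For the second statement, choose a very accurate $m$-strainer $(a_i,b_i)$ at $p$ with unique geodesics $[pa_i]$, and lift it.
Near $p_n$, the derivative of $f_n$ toward $a_{i,n}$ is $\eps$-close to a constant $c_i$.
Thus $f_n+\sum c_i\dist_{a_{i,n}}$ is $C\eps$-Lipschitz there, and the functions $\dist_{a_{i,n}}$ are as close to affine as we wish.
\end{proof}

\subsection{Charts and smoothings}

The lemmas of this subsection are proved in Sections~\ref{sec:charts}--\ref{sec:almost}.
Using the pointed Gromov--Hausdorff distance, set
\[\omega(x,r)=k^2r^2+\tfrac1r\, d_{GH}\bigl(B(x,r),B(0,r)_{\R^m}\bigr).\]
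Below, $\Lambda\ll\Lambda_1$ are large constants that depend only on $m$.
Suppose $\omega(x,\Lambda r)\le\eps$.
An \emph{$\eps$-chart of scale $r$} at $x$ is an $\eps$-affine, $(1+\eps)$-bi-Lipschitz open embedding $\Psi\colon B(x,1000r)\to\R^m$ with $\Psi(x)=0$.
We always assume that $\eps$ is less than a small dimensional constant.

\begin{lem}\label{chart}
\begin{itemize}
\item[(a)] If $\omega(x,\Lambda r)\le\eps$, then there are a $C\eps$-chart $\Psi$ of scale $r$ at $x$ and a $C\eps$-Lipschitz function $f$ such that all $f\pm\Psi^i$ are $C\eps/r$-concave.
\end{itemize}
Now let $\Psi$ be any $\eps$-chart of scale $r$ at $x$.
\begin{itemize}
\item[(b)] If $u$ is $L$-Lipschitz and $\eps'$-affine on $B(x,500r)$, then $u-\ell\circ\Psi$ is $C(\eps'+L\eps)$-Lipschitz on $B(x,100r)$ for some linear $\ell$.
In particular, two $\eps$-charts differ by an isometry of $\R^m$ and a $C\eps$-Lipschitz map.
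\item[(c)] For $y\in B(x,10r)$, the function $w_y=\frac12\dist_y^2-\frac12|\Psi-\Psi(y)|^2$ is $C\eps r$-Lipschitz on $B(x,10r)$.
\end{itemize}
\end{lem}

By (a), if $\omega(x,\Lambda r)$ is small, then
\begin{equation}\label{mono}
\omega(y,\rho)\le C\omega(x,\Lambda r)\qquad\text{for } y\in B(x,100r),\ \rho\le100r.
\end{equation}
It follows that $\omega(\cdot,r)\le\vk(\delta)$ on any compact subset of $U^\delta$ for all small $r$.
Put
\[\omega_s(y)=\omega(y,\Lambda_1s),\qquad \nu_s=\omega_s/s^2.\]

\begin{lem}\label{smoothing}
Suppose $\omega_s$ is small in the $\Lambda_1s$-neighborhood of a compact set $W$.
Then a neighborhood of $W$ has a smooth structure and a smooth metric $\hat g$ such that
\[|g-\hat g|\le C\omega_s,\qquad |\Rm\hat g|\le C\nu_s.\]
There is also a linear smoothing operator $u\mapsto\hat u$ with the following properties at any $y\in W$.
If $u$ is $L$-Lipschitz on $B(y,\Lambda_1s)$, then
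\begin{itemize}
\item[(i)] $|\hat u-u|\le CLs$, $|\nabla\hat u|\le CL$, and $|\Hess\hat u|\le CL/s$;
\item[(ii)] $\Hess\hat u\le C(\lambda+L\omega_s/s)\hat g$ if $u$ is $\lambda$-concave there, $\lambda\ge0$;
\item[(iii)] $|\nabla(\hat u-u)|\le C(\eps+L\omega_s)$ almost everywhere if $u$ is $\eps$-affine there.
\end{itemize}
\end{lem}

By a \emph{smoothing at scale $s$} we mean the one built in the proof of this lemma.
Curvatures, Hessians, and their integrals always refer to $\hat g$.
Denote by $\sigma_2$ the second elementary symmetric function of eigenvalues.

\begin{lem}\label{bochner}
Let $u^i$ be $C$-Lipschitz functions and $f$ an $\eps$-Lipschitz function such that $f\pm u^i$ are $\eps$-concave; here $\eps,s\le1$.
Set $b=C(\eps+\omega_s/s)$ with large $C$, and $H=b\hat g-\Hess\hat f$.
Then $H\ge\frac b2\hat g$, $\pm\Hess\hat u^i\le H$, and the Kulkarni--Nomizu products of the forms $\Hess\hat u^i$ are bounded by $C\sigma_2(H)$.
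For any Lipschitz $\varphi\ge0$ with compact support,
\begin{align*}
\int\varphi\tr H&\le C\eps\int(\varphi+|\nabla\varphi|)+Cs\int\varphi\nu_s,\\
\int\varphi\,\sigma_2(H)&\le C\eps\int(\varphi+|\nabla\varphi|)\tr H+C\int\varphi(\eps+\omega_s)\nu_s,\\
\Bigl|\int\varphi\Ric(\nabla\hat u^i,\nabla\hat u^i)\Bigr|&\le C\int\bigl(\varphi\,\sigma_2(H)+|\nabla\varphi|\tr H\bigr).
\end{align*}
\end{lem}

\begin{keylem}\label{key}
If $\omega(x,\Lambda r)\le\eps$ and $\eps$ is small, then for all $s\le cr$
\[\int_{B(x,10r)}\nu_s\le C\eps r^{m-2}.\]
\end{keylem}

\subsection{Dual curvature tensor}

Fix a small dimensional constant $\delta_0$, and put $U=U^{\delta_0}$.
Choose a sequence of scales $s\to0$, smoothings at these scales on compact sets that exhaust $U$, and a nonprincipal ultrafilter.
For densities that are locally bounded in $L^1$, we denote by $\lim$ the weak limit of the corresponding measures along the ultrafilter.
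These choices are rescaled together with $A$.

Regard $\Rm$ as a bilinear form on bivectors.
For a Lipschitz map $u$ to $\R^{m-2}$, write $du=du^1\wedge\dots\wedge du^{m-2}$.
By the key lemma, we can define measures on $U$ by
\[\nu=\lim\nu_s,\qquad\s=\lim\Sc,\qquad\hat\q(u,v)=\lim\Rm(*du,*dv).\]
Our normalization is that $\Sc$ is twice the Gauss curvature in dimension 2.
Note that $|\s|\le C\nu$ and, on any open set,
\begin{equation}\label{dom}
|\hat\q(u,v)|\le C\prod_i(\Lip u^i\cdot\Lip v^i)\cdot\nu.
\end{equation}
The \emph{dual curvature tensor} and the \emph{scalar curvature} of $A$ are
\begin{align*}
\q(u,v)&=\hat\q(u,v)|_{A^\circ}+(2\pi-\theta)\cdot Ju\cdot Jv\cdot\Hm|_{A'},\\
\m&=\s|_{A^\circ}+2(2\pi-\theta)\cdot\Hm|_{A'}.
\end{align*}
Multilinearity and the chain rule are immediate.
Local finiteness and independence of the choices are parts of the main theorem.

Let $\Psi$ be an $\eps$-chart of scale $r$.
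For sets $I,J$ of $m-2$ indices, the formula $\rr^\Psi(*e^I,*e^J)=\hat\q(\Psi^I,\Psi^J)$ defines a measure $\rr^\Psi$ with values in algebraic curvature tensors on $\R^m$.
In the chart, $g$ is the Euclidean metric plus a measurable field $h$ with $|h|\le C\eps$.
A \emph{bump of scale $r$} is a smooth function $\varphi$ supported in $B(0,3r)\subset\R^m$ with $|D^i\varphi|\le Cr^{-i}$ for $i\le3$.
The \emph{linearized curvature} $L^\Psi(\varphi)$ is the algebraic curvature tensor whose sectional curvature on $X\wedge Y$ is
\[-\frac12\int_{\R^m}\bigl[h(Y,Y)\,\partial_X^2\varphi+h(X,X)\,\partial_Y^2\varphi-2h(X,Y)\,\partial_X\partial_Y\varphi\bigr]\]
for orthonormal $X,Y$.
The following is proved in Section~\ref{sec:almost}.

\begin{prop}\label{local}
Let $\Psi$ be an $\eps$-chart of scale $r$ at $x$ with domain in $U$, and let $\varphi$ be a bump of scale $r$.
\begin{itemize}
\item[(a)] $\nu\le C\s+Ck^2\vol$ on $U$.
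\item[(b)] On $B(x,10r)$, the sectional curvatures of $\rr^\Psi$ are at least $\kappa\vol-\vk(\eps)\nu$.
\item[(c)] $\rr^\Psi(\varphi\circ\Psi)=L^\Psi(\varphi)+O(\eps^2r^{m-2})$.
If $\eps$-charts $\Psi_n$ on $A_n$ converge to $\Psi$, then $\limsup|L^{\Psi_n}(\varphi)-L^\Psi(\varphi)|\le C\eps^2r^{m-2}$.
\item[(d)] For $\delta\le\delta_0$, on $U^\delta$ we have $(2\pi-\theta)\Hm|_{A'}\le C\nu$ and $|\m-\s|\le C\delta\nu$.
If $u,v$ are $C$-Lipschitz and $\eps'$-affine, then $|\q(u,v)-\hat\q(u,v)|\le C(\eps'+\delta)\nu$ there.
\end{itemize}
\end{prop}

Near a regular point $x$, take a chart $\Psi$ made of averaged distances.
By \ref{chart}(b), any tame function differs from a linear function of $\Psi$ by a function whose Lipschitz constant tends to $0$ at $x$.
So \eqref{dom} and the Radon--Nikodym theorem give a bounded field of algebraic curvature tensors $R_x$ on $T_x$ such that, for tame $u,v$,
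\begin{equation}\label{point}
\q(u,v)|_{A^\circ}=R_x(*du,*dv)\cdot\nu,\qquad\m|_{A^\circ}=\Sc(R_x)\cdot\nu.
\end{equation}
We say that $\q$ has \emph{sectional curvature at least $\kappa$} if the sectional curvatures of $R_x\cdot\nu$ are at least $\kappa\vol$; the part on $A'$ is nonnegative by definition.

\subsection{Formulation and plan}

\begin{mainthm}\label{main}
The tensor $\q$ and the measure $\m$ depend only on $A$, and have the following properties.
\begin{itemize}
\item[(i)] On a Riemannian open subset, $\q(u,v)=\Rm(*du,*dv)\vol$ and $\m=\Sc\cdot\vol$.
\item[(ii)] $\q$ has sectional curvature at least $\kappa$.
\item[(iii)] If $kr\le1$ and $u,v$ are 1-Lipschitz, then $|\q(u,v)|$ and $|\m|$ have mass at most $C(m)r^{m-2}$ in any ball of radius $r$.
\item[(iv)] Suppose $m$-dimensional spaces $A_n$ without boundary and with curvature at least $\kappa$ converge to $A$.
If arrays of tame functions $u_n,v_n$ $C^1$-delta converge to arrays of test functions $u,v$, then $\q_n(u_n,v_n)\rightharpoonup\q(u,v)$.
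Also $\m_n\rightharpoonup\m$.
\end{itemize}
\end{mainthm}

Here convergence of spaces is pointed Gromov--Hausdorff convergence, and measures are pushed to $A$ by the approximations.

Part (ii) follows from \ref{local}(b), since $\eps$ can be taken arbitrarily small near a regular point.
At a smooth point, normal coordinates are $O(r^2)$-charts of scale $r$.
Thus $\nu$ has bounded density, and \ref{local}(c) gives (i).
We prove (iii) and (iv) for arbitrary choices in the construction.
Independence of the choices then follows from (iv) with $A_n=A$.
Given (iii), part (iv) reduces to the following.

\begin{prop}\label{three}
Let $\lambda$ be a weak partial limit of $\q_n(u_n,v_n)$ in \ref{main}(iv). Then $\lambda$ agrees with $\q(u,v)$ on each of the sets
\[\text{(i) } A'',\qquad\text{(ii) } A',\qquad\text{(iii) } A^\circ.\]
The same holds for $\m_n$ and $\m$.
\end{prop}

Section~\ref{sec:three} proves \ref{main}(iii) and \ref{three}(i).
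Sections~\ref{sec:two} and \ref{sec:reg} prove \ref{three}(ii) and \ref{three}(iii).
The corollaries in the introduction follow at once.

\part*{Proofs}

\section{Singularities of codimension 3}\label{sec:three}

\subsection{Strained balls}

Given $m-2$ pairs of points $a_i,b_i$, set
\[F^i=\widetilde\dist_{b_i}-\widetilde\dist_{b_i}(p),\qquad f=\sum_i(\widetilde\dist_{a_i}+\widetilde\dist_{b_i}),\]
with averaging over very small balls.
The ball $B=B(p,100)$ is called \emph{$\eps$-strained} if $k\le\eps$, these pairs form an $(m-2,\eps)$-strainer at every point of $B$, and the following holds on $B$.
The function $f$ is $\eps$-Lipschitz; $f\pm F^i$ are $\eps$-concave; the gradients $\nabla F^i$ are orthonormal up to $\eps$, and $\eps$-close to the directions to $a_i$.
In particular, $F$ is $C\eps$-affine.
A sufficiently accurate strainer at $p$ gives such a ball after rescaling, in $A$ and in all spaces Gromov--Hausdorff close to it.

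Let $\delta\le\delta_0$ and $\bar\eps=\eps+\vk(\delta)$.
On compact subsets of $B\cap U^\delta$, for small $s$, the map $\hat F$ is a submersion.
Denote by $K$ the Gauss curvature of its level surfaces.
Let $H$ be as in \ref{bochner} for $F$ and $f$.
By the Gauss formula, $K$ differs from the sectional curvature in the same direction by at most $C\sigma_2(H)$.
Set
\[\hh=\lim\tr H,\qquad\tau=\lim\sigma_2(H),\qquad\kk=\lim K|d\hat F|.\]
By the coarea formula, $\kk$ is obtained by integrating the curvature of level surfaces over the levels.

\begin{lem}\label{err}
There is a measure $\ee\ge\tau$ on $B\cap U^\delta$ such that
\[|\kk-\hat\q(F,F)|\le\ee,\quad|\tfrac12\s-\hat\q(F,F)|\le\ee,\quad\kk\ge-\ee,\quad\nu\le C(\kk+\ee).\]
For Lipschitz $\varphi\ge0$ compactly supported in this set, with local Lipschitz constant $|\nabla\varphi|$,
\[\ee(\varphi)\le C\hh(\varphi+|\nabla\varphi|)+C\bar\eps\,\nu(\varphi).\]
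Moreover, $\hh(B(x,\rho)\cap U^\delta)\le C\eps\rho^{m-1}$ for $x\in B(p,50)$ and $\rho\le20$.
\end{lem}

\begin{proof}
Let $\mathfrak v=\lim\sum_i\Ric(\nabla\hat F^i,\nabla\hat F^i)$.
By \ref{chart}, near any point there is a $\vk(\delta)$-chart $\Psi$ whose first $m-2$ coordinates differ from $F$ by a $C\bar\eps$-Lipschitz map.
Let $\rr_{ab}$ be the sectional curvatures of $\rr^\Psi$ in the coordinate planes.
Up to $O(\bar\eps\nu)$,
\[\hat\q(F,F)=\rr_{m-1,m},\qquad\tfrac12\s=\sum_{a<b}\rr_{ab},\qquad\mathfrak v=\sum_{a\le m-2}\sum_{b\ne a}\rr_{ab}.\]
By \ref{local}(b), $\rr_{ab}\ge-k^2\vol-\bar\eps\nu$.
By the Gauss formula, $|\kk-\hat\q(F,F)|\le C(\tau+\bar\eps\nu)$.
Together with \ref{local}(a), this gives the first four inequalities for
\[\ee=C\bigl(\tau+\mathfrak v+C(\bar\eps\nu+k^2\vol)\bigr).\]
The bound on $\ee(\varphi)$ follows from \ref{bochner}, since $k^2\vol\le C\hh$.
The bound on $\hh$ follows from the first inequality in \ref{bochner}: by (B), we can cut off $S^\delta$ with an arbitrarily small contribution to $\int|\nabla\varphi|$.
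\end{proof}

\begin{obs}\label{descent}
Let $\bar\eps$ be small, and let $y\ne y'$ lie on one level of $\hat F$ in a fixed compact subset of $B(p,20)\cap U^\delta$.
For small $s$, there is a path in this level that starts at $y$ and immediately decreases the distance to $y'$.
\end{obs}

Indeed, $|F(y)-F(y')|\le C\bar\eps|y-y'|$; this follows from \ref{smoothing}(iii) if $|y-y'|<\sqrt s$, and from \ref{smoothing}(i) otherwise.
Since $F$ is $C\eps$-affine, the derivative of $\hat F$ along $[yy']$ near $y$ is $O(\bar\eps)$.
It remains to project a short initial part of $[yy']$ to the level.

\subsection{Mass bound}

\begin{prop}\label{strained}
There is $\eps_0(m)>0$ such that $\nu(B(p,1)\cap U)\le C$ whenever $B(p,100)$ is $\eps_0$-strained.
\end{prop}

\begin{proof}
Take $\delta=\delta_0$ and $S=S^{\delta_0}$. For small $\rho>0$, set
\[u_1=\tfrac1\rho\dist_S,\qquad u_2=10\dist_{A\setminus B(p,3)},\qquad u=\min\{u_1,u_2\}.\]
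The set $\{u\ge1\}$ is compact in $U$, so $n(a)=\nu\{u>a\}$ is finite for $a\ge1$.
It suffices to bound $n(3)$ independently of $\rho$.

Let $\ell=1/\rho$ on the closed $5\rho$-neighborhood of $S$, and $\ell=1$ elsewhere.
On $\{1<u<4\}$, the function $u$ is locally $C\ell$-Lipschitz and $C\ell^2$-concave.
By (B) and \ref{err}, the integrals $\int\ell^2\,d\vol$ and $\int\ell\,d\hh$ over $B(p,4)\cap U$ are at most $C$.

Fix $2\le a<a'\le3$; put $d=a'-a$ and $a_j=a+jd/10$.
For $t\in\R^{m-2}$ and $b\in[a_2,a_4]$, let $E$ be the union of the components of $\{\hat F=t,\ \hat u\ge b\}$ that meet $\{u\ge a_6\}$, and let $N$ be their number.
For almost all $(t,b)$, the set $E$ is a compact smooth surface.
By the Gauss--Bonnet formula,
\begin{equation}\label{GBineq}
\int_EK\le4\pi N+\int_{\partial E}(-\kappa_g)^+,
\end{equation}
where $\kappa_g$ is the geodesic curvature.

By \ref{smoothing}(ii) and \ref{bochner}, the Hessian of the restriction of $\hat u$ to a level surface is at most $C(\ell^2+\ell\tr H)$.
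So $-\kappa_g$ is at most this quantity divided by the norm of the gradient of the restriction.
Integrate over $t$ and average over $b$.
By the coarea formula, the last term in \eqref{GBineq} contributes at most $C/d$ in the limit.

To estimate $N$, choose a point $y$ in each component.
If possible, choose it so that $u_1(y)=a_5$ and $u_2(y)\ge a_5$.
Then $y$ is $4\rho$-close to $S$ and at distance at least $cd\rho$ from $\partial E$.
Otherwise, choose $y$ with $u(y)\ge a_6$.
In this case, a connected subset of $E\cap B(y,cd)$ that contains $y$ cannot reach the value $u_1=a_5$, so it misses $\partial E$.

Suppose $y$ and $y'$ lie in different components.
Minimize $\dist_{y'}$ over the component of $y$ in $E\cap\bar B(y',|y-y'|)$.
By \ref{descent}, the minimum is attained on $\partial E$.
Thus the chosen points of the first kind are $cd\rho$-separated, and those of the second kind are $cd$-separated.
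The $F$-image of a $\rho$-ball has measure at most $C\rho^{m-2}$.
So (B) gives $\int N\,dt\le Cd^{-m}$.

Let $\varphi$ be a cutoff function of $u$ that vanishes for $u\le a_6$ and equals $1$ for $u\ge a'$.
On a level surface, it differs from the indicator of $E$ only within $\{a_1\le u\le a'\}$.
Since $|K|\le C(\nu_s+\sigma_2(H))$, we get
\[\kk(\varphi)\le Cd^{-m}+C(\nu+\tau)\{a_1\le u\le a'\}.\]
Lemma~\ref{err}, with a cutoff between $a$ and $a_1$, gives $\ee\{u\ge a_1\}\le C/d+C\bar\eps\, n(a)$.
As $n(a')\le\nu(\varphi)\le C(\kk+\ee)(\varphi)$, we obtain
\[n(a')\le C\bigl(n(a)-n(a')\bigr)+C\bar\eps\,n(a)+Cd^{-m}.\]
Only the last constant depends on $\delta_0$.
Choose $\eps_0$ and $\delta_0$ so that $C\bar\eps\le\frac12$.
Then $n(a')\le\vartheta\,n(a)+C(a'-a)^{-m}$ with $\vartheta=\vartheta(m)<1$.
Iterating along the levels $2+\beta^j$, where $\vartheta<\beta^m<1$, gives $n(3)\le C$.
\end{proof}

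Set $\mu=\nu+\Hm|_{S^{\delta_0}}$.
By \eqref{dom} and \ref{local}(d), both $\q$ and $\m$ are dominated by $C\mu$.

\begin{prop}\label{mass}
If $kr\le1$, then $\mu(B(x,r))\le Cr^{m-2}$.
\end{prop}

\begin{proof}
By (B), we only need to estimate $\nu$.
We claim that any such ball is covered by a set of $\nu$-measure at most $Cr^{m-2}$ together with finitely many balls whose radii satisfy $\sum r_i^{m-2}\le\frac12r^{m-2}$.

Otherwise, take counterexamples with $C\to\infty$, rescale to $r=1$, and pass to a limit, which may be collapsed.
Fix a strainer accuracy much smaller than $\eps_0$.
By (A), the non-strained points of the closed unit ball in the limit are covered by finitely many open balls with $\sum r_i^{m-2}<\frac12$.
The remaining set is compact.
By \ref{strained}, each of its points has a neighborhood whose lifts have uniformly bounded $\nu$-measure.
This is a contradiction.

Apply the claim repeatedly to the new balls.
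We get $\nu(B(x,r)\setminus Z)\le2Cr^{m-2}$, where $\Hm(Z)=0$.
By the key lemma, $\nu(Z)=0$.
\end{proof}

This proves \ref{main}(iii).
It also gives $|\lambda|(B(x,r))\le\mathrm{const}\cdot r^{m-2}$ locally for the limits in \ref{three}.
Since $\Hm(A'')=0$, part \ref{three}(i) follows.

\section{Singularities of codimension 2}\label{sec:two}

\begin{prop}\label{edge}
Suppose $(A_n,p_n)\to(\R^{m-2}\times\Cone(\theta),0)$, where $0<\theta<2\pi$.
Assume that $B(p_n,100)$ is $\eps_n$-strained, $\eps_n\to0$, and $F_n$ converges to the projection to $\R^{m-2}$.
Let $u_n,v_n$ be uniformly Lipschitz tame arrays such that the matrices $\langle\nabla u_n^a,\nabla F_n^i\rangle$ and $\langle\nabla v_n^a,\nabla F_n^i\rangle$ converge in $L^\infty$ to constant matrices $P$ and $Q$.
Then, in the unit ball,
\[\q_n(u_n,v_n)\rightharpoonup\det P\cdot\det Q\cdot\zeta,\qquad\m_n\rightharpoonup2\zeta,\]
where $\zeta$ is $(2\pi-\theta)\Hm$ on the axis.
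\end{prop}

We omit the index $n$, fix a small $\delta$, and write $S=S^\delta$.
In this section, $o(1)$ tends to $0$ as $n\to\infty$ for fixed $\delta$ and $\theta$, and $c>0$ is a small constant depending on $m$ and $\theta$.
For each $n$, the limit $s\to0$ is taken first.

The set $S\cap B(p,10)$ is $o(1)$-close to the axis.
By the key lemma, $\nu$ tends to $0$ on compact sets away from the axis.
Apply \ref{err} with a cutoff at distance $\rho\to0$ from $S$.
Using (B) and \ref{mass}, we get
\begin{equation}\label{esmall}
\ee(B(p,10)\cap U^\delta)\le C\vk(\delta)+o(1).
\end{equation}

\subsection{Polygons in level surfaces}

Let $z\in S\cap B(p,10)$.
By the Bishop--Gromov inequality, $\theta(z)\ge\theta-o(1)$.
Any limit of such tangent cones $T_z$, as $n\to\infty$, has no boundary and is split by the strainer.
Hence, for all small $\rho$, the space $(\frac1\rho A,z)$ is $o(1)$-close to $\R^{m-2}\times\Cone(\theta(z))$, with rescaled $F$ close to the projection.
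The error $o(1)$ is uniform in $z$; the threshold for $\rho$ need not be.

Points away from the axis of this model lie in $U^\delta$.
So $|F(y)-F(z)|\ge(1-o(1))|y-z|$ for $y\in S$ near $z$.
Therefore each level $F=t$, $|t|\le2$, meets $S\cap B(p,10)$ in a finite set $Z_t$, and $|JF|=1+o(1)$ on $S$.
Set
\[a(t)=\sum_{z\in Z_t}(2\pi-\theta(z)).\]
By the area formula,
\begin{equation}\label{area}
F_*\bigl(\q(F,F)|_S\bigr)=(1+o(1))\,a(t)\,dt.
\end{equation}
In particular, $\int a\le C$ by \ref{mass}.
Also, $Z_t$ has at most $a(t)/\delta$ points.

The next construction applies to $z\in S$ with small $\rho$.
It also applies to $z=p$ with $\rho=1$, in which case $\theta(z)$ should be read as $\theta$.
Consider the \emph{ring}
\[\{\,|F-F(z)|\le c\rho,\ \ \rho/2\le\dist_z\le4\rho\,\}.\]
It is covered by a bounded number of $o(1)$-charts of scale comparable to $\rho$.
In these charts, $\hat F$ is $o(1)$-close to the vertical coordinates in the Lipschitz sense, and the transition maps are close to those of the model.
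So each level $\hat F=t$ crosses the ring as an annulus close to the model one.

\begin{lem}\label{polygon}
For small $s$ and $|t-F(z)|<c\rho$, this annulus contains a piecewise smooth simple closed curve that separates its boundary components, lies in $B(z,2\rho)$, and depends smoothly on $t$.
Its total turn, measured from the side of $z$, is $\theta(z)+e(t)$, where
\[\int|e(t)|\,dt\le o(1)\rho^{m-2}.\]
\end{lem}

\begin{proof}
Inscribe a regular polygon in the circle of radius $\rho$ in $\Cone(\theta(z))$, with a fixed large number of sides.
Its exterior angles sum to $\theta(z)$.
For the $j$th side, take a chart as in \ref{chart}(a) that covers this side and its neighbors.
Let $\ell_j$ be the affine function of this chart that corresponds to the signed distance to the side.

For $b_j$ in a fixed small multiple of $[-\rho,\rho]$, the arcs $\{\hat F=t,\ \hat\ell_j=b_j\}$ form a closed polygon.
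Its angles are $o(1)$-close to the model angles.
The geodesic curvature of the $j$th arc is at most $C(|\Hess\hat\ell_j|+|\Hess\hat F|)$.
By the first inequality of \ref{bochner} at scale $\rho$, the integral of this function over the chart is at most $o(1)\rho^{m-1}$ for small $s$.
By the coarea formula, suitable $b_j$, independent of $t$, give the required estimate.
\end{proof}

\subsection{Gauss--Bonnet formula}

Let $\psi\colon\R^{m-2}\to[0,1]$ be continuous and supported in $B(0,c/2)$.
Let $\eta$ be a continuous cutoff of $\dist_p$ that equals $1$ on $B(p,0.6)$ and vanishes outside $B(p,0.8)$.
We will show that
\begin{equation}\label{goal}
\Bigl|\,\kk|_{U^\delta}\bigl(\eta\cdot\psi\circ F\bigr)+\int a\psi-(2\pi-\theta)\int\psi\,\Bigr|\le\tfrac C\theta\vk(\delta)+o(1).
\end{equation}

Fix $n$ and a small $\sigma>0$.
For each $t\in\supp\psi$, choose $\rho=\rho(t)<\sigma$ so small that:
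\begin{itemize}
\item Lemma~\ref{polygon} applies at all $z\in Z_t$, and the balls $B(z,5\rho)$ are disjoint;
\item all points of $S\cap B(p,10)$ with $|F-t|\le2c\rho$ are $3c\rho$-close to $Z_t$;
\item if $t$ is a Lebesgue point of $a$, then the average of $|a-a(t)|$ over $B(t,c\rho)$ is less than $\sigma$;
\item if it is not, and $j-1\le a(t)<j$, then $B(t,c\rho)$ lies in a preassigned open neighborhood of the non-Lebesgue points with measure less than $\sigma2^{-j}/j$.
\end{itemize}
Select finitely many balls $B(t_i,c\rho_i)$ that cover $\supp\psi$ and such that the three times smaller balls are disjoint.
Write $\psi=\sum\psi_i$ with continuous $\psi_i\ge0$ supported in these balls.
By the last two conditions,
\begin{equation}\label{vitali}
\sum_i(1+a(t_i))\rho_i^{m-2}\le C(m,\theta),\qquad\sum_ia(t_i)\int\psi_i\to\int a\psi\quad\text{as }\sigma\to0.
\end{equation}

For $t\in\supp\psi_i$, let $D$ be the part of the level $\hat F=t$ that lies inside the polygon around $p$ and outside the polygons around the points of $Z_{t_i}$.
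It is a compact surface in $U^\delta$.

The surface $D$ is connected.
Indeed, take a point $y'$ of the same level at distance about $3$ from $p$, and minimize $\dist_{y'}$ on a component of $D$.
By \ref{descent}, the minimum is not interior.
It is not on the polygon around $z\in Z_{t_i}$ either.
To see this, note that $F$ is almost constant along $[zy']$.
So the point of $[zy']$ at distance $3\rho_i$ from $z$ is $\rho_i/2$-close to a point of the annulus outside that polygon.
The latter point lies in the same component and is closer to $y'$ than the whole polygon.
Thus every component contains the outer polygon.

Let $\chi_i$ be the Euler characteristic of $D$ with its holes filled by discs.
Then $\chi_i\le1$, and $\chi_i$ does not depend on $t$ by Ehresmann's theorem.
By the Gauss--Bonnet formula and \ref{polygon},
\[\int_DK+a(t_i)=2\pi\chi_i-\theta\]
up to the errors $e(t)$ of the polygons.

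Let $\varphi_i$ be the product of $\eta\cdot\psi_i\circ F$ with continuous cutoffs that remove the holes and change only within their rings.
Multiply the last equality by $\psi_i(t)$, integrate, and pass to the limit in $s$.
We get
\begin{equation}\label{GB}
\kk(\varphi_i)+a(t_i)\int\psi_i=(2\pi\chi_i-\theta)\int\psi_i+e_i.
\end{equation}
By \eqref{vitali}, the errors of all polygons add up to $o(1)$.
Replacing the indicator of $D$ by the cutoffs costs, in total, at most $C(\nu+\tau)$ of the union of the rings.
For the outer ring, this is at most $C\vk(\delta)+o(1)$ by \eqref{esmall}.
The other rings lie in the part of $U^\delta$ within $5\sigma$ of $S$, whose measure tends to $0$ with $\sigma$.
Hence $\sum|e_i|\le C\vk(\delta)+o(1)$ for small $\sigma$.

The left side of \eqref{GB} is at least $-\ee(\varphi_i)$.
If $\chi_i\le0$, then $2\pi(1-\chi_i)\le\frac{2\pi}\theta(\theta-2\pi\chi_i)$.
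Therefore
\[\sum_i2\pi(1-\chi_i)\int\psi_i\le\tfrac{2\pi}\theta\sum_i\bigl(\ee(\varphi_i)+|e_i|\bigr)\le\tfrac C\theta\vk(\delta)+o(1).\]
Summing \eqref{GB} and letting $\sigma\to0$ proves \eqref{goal}.

\subsection{The full tensor}

\begin{proof}[Proof of \ref{edge}]
Combine \eqref{goal}, \eqref{area}, \eqref{esmall}, \ref{err}, and \ref{local}(d).
Since $\delta$ is arbitrary and $p$ can be moved along the axis, in the unit ball we get
\[\q(F,F)\rightharpoonup\zeta,\qquad|\tfrac12\m-\q(F,F)|\to0\ \text{ in mass}.\]
It remains to show that $\q(u,v)-\det P\det Q\cdot\q(F,F)$ tends to $0$ in mass.

On $A^\circ$, use \eqref{point}.
After a change of mass $O(k^2)$, we can assume that $R_x$ has nonnegative sectional curvature.
Let $\Pi$ be the plane orthogonal to all $\nabla F^i$, and $E_\Pi$ the tensor of unit curvature on $\Pi$, extended by zero.
The density of $\frac12\m-\q(F,F)$ is $\Sigma+o(1)$, where $\Sigma=\frac12\Sc(R_x)-\sec_\Pi$.

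If a tensor $R$ has $\sec\ge0$ and $\Sigma=0$, then $R=\sec_\Pi\cdot E_\Pi$.
Indeed, for $e\perp\Pi$, all planes containing $e$ have zero curvature.
By nonnegativity, $R(e,X,X,\cdot)=0$ for all $X$, and the Bianchi identity gives $R(e,\cdot,\cdot,\cdot)=0$.
By compactness, for any $\beta>0$ there is $C_\beta$ such that
\[|R-\sec_\Pi\cdot E_\Pi|\le\beta|R|+C_\beta\Sigma\]
whenever $\sec\ge0$.
Thus $\int|R_x-\sec_\Pi\cdot E_\Pi|\,d\nu\to0$, which gives the statement on $A^\circ$.

On $A'$, we have $\frac12\m-\q(F,F)=(2\pi-\theta(z))(1-(JF)^2)\Hm$.
So $|JF|=1+o(1)$ outside a set of $\m$-measure $o(1)$.
At such a point, $F$ is almost isometric along $A'$.
Since $F$ is $o(1)$-affine, generic geodesics close to short chords of $A'$ run almost in the span of the $\nabla F^i$.
Hence $u-PF$ has derivative $o(1)$ along $A'$, and $Ju=\det P\cdot JF+o(1)$.
The same applies to $v$.
\end{proof}

\begin{proof}[Proof of \ref{three}(ii)]
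Fix $p\in A'$ and scales $r_j\to0$.
Choose strainers at $p$, with unique geodesics, whose directions tend to plus and minus an orthonormal basis of the axis.
Let their accuracy improve so slowly that $r_j$ is negligible compared to their lengths and to the neighborhoods in which $C^1$-delta convergence controls the corresponding derivatives.
If $n_j\to\infty$ fast enough, then \ref{edge} applies to $\frac1{r_j}A_{n_j}$ and the rescaled functions.
Here $P$ and $Q$ are the differentials of $u$ and $v$ along the axis.

Consequently, near the origin, the blow-up of $\lambda$ at $p$ is $\det P\det Q\cdot(2\pi-\theta(p))\Hm$ on the axis.
Observation~\ref{density} finishes the proof.
The scalar case is the same.
\end{proof}

\section{Regular points}\label{sec:reg}

\begin{proof}[Proof of \ref{three}(iii)]
Pass to a subsequence such that $\mu_n\rightharpoonup\mu_\infty$.
We can assume that the arrays are 1-Lipschitz in the region considered.
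Fix $p\in A^\circ$ and a small $\eps>0$.
By \ref{test}, there is a ball $B_0$ around $p$ such that, for large $n$, its lift lies in $U_n^\eps$, and $u_n,v_n$ are $\eps$-affine on it.
The same holds in $A$.
Let $Z\subset A^\circ\cap B_0$ be compact, and let $Z_r$ be its $r$-neighborhood.
Put $\Omega(x)=\omega(x,\Lambda r)+r^2$.
By \eqref{mono} and the key lemma,
\begin{equation}\label{Omega}
\sup_{Z_r}\Omega\to0,\qquad\limsup_{r\to0}\ r^{-2}\int_{Z_r}\Omega<\infty.
\end{equation}

Fix a radial bump $\beta\ge0$ supported in the unit ball of $\R^m$, with integral $1$.
For $x\in Z_r$, choose $C\Omega(x)$-charts $\Psi_n$ of scale $r$ at $x_n\to x$.
Along a subsequence, they converge to a chart $\Psi$.
By \ref{chart}(b), $u_n$ and $v_n$ are linear in $\Psi_n$ up to $C\eps$-Lipschitz errors, and we can assume that the linear maps converge.
By \eqref{dom} and \ref{local}(d), the measure $\q_n(u_n,v_n)$ is therefore a linear combination of the components of $\rr^{\Psi_n}$ up to $O(\eps\mu_n)$.
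The limiting combination describes $\q(u,v)$ up to $O(\eps\mu)$.

Apply \ref{local}(c) to the bump $\beta(\cdot/r)$ on $A_n$ and on $A$.
The function $\beta(\Psi/r)$ differs from $\beta_x=\beta(\dist_x/r)$ by $O(\Omega(x))$, while the measures involved have mass $O(\Omega(x)r^{m-2})$ in $B(x,3r)$.
Hence
\[|(\lambda-\q(u,v))(\beta_x)|\le C\eps(\mu+\mu_\infty)(\beta_x)+C\Omega(x)^2r^{m-2}.\]
Multiply by $r^{-m}$, integrate over $x\in Z_r$, and let $r\to0$.
The functions $r^{-m}\int_{Z_r}\beta_x\,dx$ converge boundedly to the indicator of $Z$, since the points of $Z$ are regular.
The last term disappears by \eqref{Omega}.
So
\[|(\lambda-\q(u,v))(Z)|\le C\eps(\mu+\mu_\infty)(Z).\]
Such balls $B_0$ cover $A^\circ$, and $\eps$ is arbitrary, so the statement follows.
For $\m$, use the trace of $\rr^\Psi$.
\end{proof}

\part*{Details}

\section{Charts}\label{sec:charts}

We use the Hyers--Ulam theorem \cite{HU}: a function on a convex domain in $\R^m$ that satisfies the concavity inequality up to an additive error $e$ is $Ce$-close to a concave function.
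By separation, if it also satisfies the convexity inequality up to $e$, then it is $Ce$-close to an affine function.

\begin{proof}[Proof of \ref{chart}]
Rescale to $r=1$.

(a) Let $a_0,\dots,a_m$ be the vertices of a regular simplex centered at $0$ that contains $B(0,10^4)$.
Take $\Lambda$ much larger than its diameter.
Choose a $C\eps$-approximation $\iota\colon B(0,\Lambda)\to B(x,\Lambda)$ with $\iota(0)=x$, and put $u_i=\frac12\dist^2_{\iota(a_i)}$.
The equations
\begin{equation}\label{defPsi}
u_i=\tfrac12|\Psi-a_i|^2+w,\qquad i=0,\dots,m,
\end{equation}
define $\Psi$ and $w$; the map $\Psi$ is an affine function of the differences $u_i-u_0$.
We have $\Psi\circ\iota=\mathrm{id}+O(\eps)$.
Hence $|y-z|^2=|\Psi(y)-\Psi(z)|^2+O(\eps)$.

Fix a regular point $y\in B(x,2000)$.
For a point $z$, let $\xi_z\in T_y$ be the initial velocity of a geodesic $[0,1]\to A$ from $y$ to $z$, and let $v_z=\Psi(z)-\Psi(y)$.
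Hinge comparison gives
\[\langle\xi_z,\xi_{z'}\rangle\le\langle v_z,v_{z'}\rangle+C\eps.\]
Given $z,z'\in B(x,\Lambda/10)$, add two points whose vectors $v$ are $-v_z+O(\eps)$ and $-v_{z'}+O(\eps)$.
Sum the sixteen inequalities for these four points.
The left side becomes $|\sum\xi|^2\ge0$, and the right side is $O(\eps)$.
So each inequality is an equality up to $O(\eps)$.

Almost everywhere, $\nabla(\frac12\dist_z^2)=-\xi_z$.
It follows that
\[\langle\nabla\Psi^a,\nabla\Psi^b\rangle=\delta^{ab}+O(\eps),\qquad\langle\nabla\Psi^a,\xi_z\rangle=v_z^a+O(\eps).\]
Since $\dim T_y=m$, we get $\xi_z=\sum_av_z^a\nabla\Psi^a+O(\eps)$.
Thus $w_z$ and $w$ are $C\eps$-Lipschitz.

For almost every pair of endpoints, the geodesic between them spends zero time in a given null set.
Along such a geodesic, $|\Psi'|=1+O(\eps)$ almost everywhere.
By comparison, the measures $D_i=1+C\eps-u_i''$ are nonnegative, and $|\Psi''|\le C\sum D_i$.
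Let $\lambda_i\ge c$ be the barycentric coordinates of $\Psi$ in the simplex.
Differentiate \eqref{defPsi} twice, and use $\sum\lambda_i(\Psi-a_i)=0$:
\[w''=\sum\lambda_iu_i''-|\Psi'|^2\le C\eps-c\sum D_i.\]
So $f\pm\Psi^a$ are $C\eps$-concave for $f=Cw$; by continuity, this holds along all geodesics.
As $f$ is $C\eps$-Lipschitz, $\Psi$ is $C\eps$-affine.
Together with $|\Psi'|=1+O(\eps)$, this shows that $\Psi$ is $(1+C\eps)$-bi-Lipschitz.
It is open by invariance of domain, since $m$-strained points have Euclidean neighborhoods.
Finally, subtract $\Psi(x)$.

(b) In the chart, geodesics deviate from linearly parametrized segments by $O(\eps)$.
Put $e=\eps'+L\eps$.
By the Hyers--Ulam theorem, $u-\ell\circ\Psi$ has oscillation at most $Ce$ on $B(x,200)$ for some linear $\ell$.
This function is also $Ce$-affine.
So its initial derivative along any geodesic of length about $1$ starting in $B(x,150)$ is $O(e)$.
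At a regular point of differentiability, apply this to $m$ geodesics with almost orthogonal directions.
We get that the gradient is $O(e)$ almost everywhere.

(c) This was shown for the chart in (a), and (b) extends it to any chart.
\end{proof}

\section{Smoothing and Bochner formula}

\begin{proof}[Proof of \ref{smoothing}]
Take a maximal $s/(2\Lambda)$-separated set $\{x_j\}$ near $W$, and charts $\Phi_j$ of scale $s$ at $x_j$ given by \ref{chart}(a).
Color the points in $N=N(m)$ colors so that points of one color are more than $6s$ apart.
Put $r_i=3s-is/N$.
All $C^l$-norms below are taken after rescaling by $1/s$.

We replace $\Phi_j$ by $\Psi_j$, one color at a time.
After step $i$, we require that $\Psi_j-\Phi_j$ is $O(\omega_s)$-Lipschitz and of size $O(\omega_ss)$.
We also require that the transition maps between the treated balls $B(x_j,r_i)$ are smooth and $O(\omega_s)$-close to isometries in $C^{10}$.

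At step $i$, choose smooth functions $\chi_l$ with bounded $C^{10}$-norms, supported in the previously treated balls $B(x_l,r_{i-1})$, whose sum is $1$ on the union of the corresponding balls $B(x_l,r_i)$.
For $x_j$ of color $i$, set
\[\Psi_j=\Phi_j+\sum_{|x_l-x_j|\le6s}\chi_l\cdot(I_{jl}\circ\Psi_l-\Phi_j).\]
Here $I_{jl}$ is an isometry given by \ref{chart}(b), for which the expression in parentheses is $O(\omega_s)$-Lipschitz and of size $O(\omega_ss)$.
On the overlaps, $\Psi_j=\sum\chi_l\cdot I_{jl}\circ\Psi_l$, so both requirements hold.
There are only $N$ steps, so by \eqref{mono} one constant $\Lambda_1$ serves for all of them.
In the end, after a translation, $\Psi_j$ is an $\eps_j$-chart, where $\eps_j\le C\omega_s$ on $B(x_j,10s)$.

Choose a partition of unity $\varphi_j$ such that, in the chart $\Psi_j$, the function $\varphi_j$ is supported in $B(0,\frac32s)$, has bounded $C^{10}$-norm, and is at least $c$ on $B(0,s)$.
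Let $\hat g$ be the sum of the Euclidean metrics of the charts with weights $\varphi_j$.
In each chart, $\hat g$ is $O(\omega_s)$-close to the Euclidean metric in $C^9$.
This gives the bounds on $g-\hat g$ and $\Rm$.

Let $\hat u(y)$ be the average of $u$ with weight $\beta(|y-z|_{\hat g}/s)$, where $\beta\ge0$ is a fixed smooth function on $[0,\infty)$, constant near $0$ and supported in $[0,\frac12]$.
In a chart, the normalized kernel is $O(\omega_s)$-close in $C^2$ to a convolution kernel.
So $\hat u$ differs from a Euclidean mollification by $O(L\omega_ss)$ in $C^2$.
This gives (i) and, by \ref{chart}(b), also (iii).

For (ii), recall that geodesics in the chart deviate from segments by $O(\omega_ss)$.
By the Hyers--Ulam theorem, $u-\lambda|\Psi_j|^2$ is $CL\omega_ss$-close to a concave function of $\Psi_j$.
Now mollify; the Christoffel symbols of $\hat g$ add only $O(L\omega_s/s)$ to the Hessian.
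\end{proof}

\begin{cor}\label{subadd}
If $\omega$ is small at all scales up to $Cs$ near $y$, then
\[\omega_s(y)\le C\sum_{|x_j-y|\le Cs}\omega(x_j,s/2).\]
\end{cor}

\begin{proof}
Denote the sum by $e$.
By \eqref{mono}, $\omega(\cdot,s/(2\Lambda))\le Ce$ on a ball around $y$ whose radius is a large multiple of $\Lambda_1s$.
Smooth this ball at scale $s/(2\Lambda\Lambda_1)$.
The resulting metric is $(1+Ce)$-bi-Lipschitz to $g$, has curvature bounded by $Ce/s^2$, and the ball has almost Euclidean volume.
By the injectivity radius estimate of \cite{CGT}, normal coordinates at $y$ exist up to radius $2\Lambda_1s$.
They are $(1+Ce)$-bi-Lipschitz.
Finally, $k^2s^2\le Ce$.
\end{proof}

\begin{proof}[Proof of \ref{bochner}]
By \ref{smoothing}, $H\ge\frac b2\hat g$, $\pm\Hess\hat u^i\le H$, and $|H|\le C(\eps+\omega_s)/s$.
In particular, $|\Hess\hat f|\le C\tr H$.

Let $\lambda_1\ge\lambda_2\ge\dots$ be the eigenvalues of $H$.
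In its eigenbasis, any form $P$ with $\pm P\le H$ satisfies $|P_{ab}|\le\sqrt{\lambda_a\lambda_b}$.
A nonzero component of a Kulkarni--Nomizu product involves two pairs of distinct indices.
So it is bounded by $C\lambda_1\lambda_2\le C\sigma_2(H)$.

The first inequality follows by integrating $\tr H=mb-\Delta\hat f$ by parts.
For the others, we use Bochner's formula
\[2\sigma_2(\Hess v)-\Ric(\nabla v,\nabla v)=\operatorname{div}(\Delta v\cdot\nabla v-\nabla_{\nabla v}\nabla v).\]
With $v=\hat u^i$, it gives the third inequality.
With $v=\hat f$, it gives
\[\int\varphi\,\sigma_2(\Hess\hat f)\le C\eps\int|\nabla\varphi|\tr H+C\eps^2\int\varphi\nu_s.\]
It remains to note that
\[\sigma_2(H)\le\sigma_2(\Hess\hat f)+(m-1)b\tr H,\qquad b\tr H\le C\eps\tr H+C(\eps+\omega_s)\nu_s.\qedhere\]
\end{proof}

\section{Linearization}

Let $\Psi$ be an $\eps$-chart of scale $1$; we use it to identify points with their coordinates.
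By \ref{chart}(c), the equation $|\nabla\frac12\dist_y^2|^2=\dist_y^2$ reads
\begin{equation}\label{eik}
h_z(z-y,z-y)=2\,\partial_{z-y}w_y(z)-2w_y(z)+O(\eps^2)
\end{equation}
for every $y$ and almost every $z$ near the origin.

\begin{lem}\label{lin}
Let $\Psi$ be an $\eps$-chart of scale $r$ at $x$, and $\varphi\ge0$ a bump of scale $r$.
\begin{itemize}
\item[(a)] The sectional curvatures of $L^\Psi(\varphi)$ are at least $\kappa\int\varphi-\vk(\eps)\eps r^{m-2}$.
\item[(b)] Suppose $\varphi\ge c$ on $B(0,r)$. For any $\eta>0$ there is $C_\eta$ such that, if $\eps$ is small depending on $\eta$, then
\[\omega(x,r/2)\le C_\eta\bigl(r^{2-m}\Sc L^\Psi(\varphi)+Ck^2r^2\bigr)+\eta\eps.\]
\end{itemize}
\end{lem}

\begin{proof}
Assume $r=1$, and consider a sequence of counterexamples with $\eps\to0$.
Pass to a subsequence such that the bumps converge in $C^2$, $\kappa/\eps\to\bar\kappa$, $k^2/\eps\to\bar k^2$, and $h/\eps\to\bar h$ weakly-$*$.
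By \ref{chart}(c) and symmetry in $y,z$, we can also assume that $w_y(z)/\eps$ converges uniformly to a Lipschitz function $\bar w(y,z)$.
The bi-Lipschitz bound gives $|\bar w(y,z)|\le C|y-z|^2$.
Pass to the limit in \eqref{eik}, and integrate along rays from $y$.
For almost all pairs, we get
\begin{equation}\label{ray}
\bar w(y,z)=\frac12\int_0^1\bar h_{y+t(z-y)}(z-y,z-y)\,dt.
\end{equation}

(a) Take a Euclidean triangle $\Delta$ in the chart and a point $p$ inside it.
The three $\kappa$-comparison angles at $p$ have sum at most $2\pi$.
In a small triangle of curvature $\kappa$, each angle exceeds the Euclidean angle for the same sides by $\frac13\kappa\cdot\mathrm{area}$, to first order.
Thus, in the limit,
\[\mathcal A(\bar w)+\tfrac13\bar\kappa\cdot\mathrm{area}\,\Delta\le0,\]
where $\mathcal A$ is the linearization of the sum of Euclidean comparison angles in the six distances.

This inequality is linear, so we can average it over translations and assume that $\bar h$ is smooth.
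By \eqref{ray}, $\bar w$ is then the first variation of half the squared distance when $t\bar h$ is added to the Euclidean metric on the plane of $\Delta$.
On this surface, the actual angles at $p$ sum to $2\pi$.
Shrinking $\Delta$ homothetically to $p$, the same expansion of angles gives
\[\mathcal A(\bar w)=-\bigl(\tfrac13\dot K(p)+o(1)\bigr)\cdot\mathrm{area}\,\Delta,\]
where $\dot K$ is the linearized Gauss curvature.
Hence $\dot K\ge\bar\kappa$.
So the linearized curvature of the original $\bar h$ has sectional curvature at least $\bar\kappa$ as a distribution, which proves (a).

(b) Take counterexamples with $C_\eta\to\infty$, and with $\eps\to0$ so fast that $C_\eta\vk(\eps)\to0$.
Choose $C>m(m-1)\int\varphi$.
By (a), the first term on the right side is at least $-o(\eps)$.
Therefore $\omega(x,1/2)\ge(\eta-o(1))\eps$.

On the other hand, $\omega(x,1/2)\le C\eps$, so the expression in parentheses is at most $o(\eps)$.
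By (a), it follows that $\bar k=0$ and that the linearized curvature of $\bar h$ vanishes on $B(0,1)$.
By the Saint-Venant compatibility theorem, $\bar h=DV+DV^{\mathsf T}$ for a vector field $V$, which is continuous by Korn's inequality.
Then \eqref{ray} gives $\bar w(y,z)=\langle V(z)-V(y),z-y\rangle$.
Hence $\Psi+\eps V\circ\Psi$ distorts distances by $o(\eps)$; for close pairs, use the bi-Lipschitz bound and continuity of $V$.
This map is continuous and close to $\Psi$, so by a degree argument it is an $o(\eps)$-approximation of $B(x,1/2)$ onto a Euclidean ball.
Thus $\omega(x,1/2)=o(\eps)$, a contradiction.
\end{proof}

\begin{lem}\label{stable}
Let $\Psi$ be an $\eps$-chart of scale $r$ at $x$, and $\varphi$ a bump of scale $r$.
Adding to $\Psi$ a $C\eps$-Lipschitz map that vanishes at $x$ changes $L^\Psi(\varphi)$ by $O(\eps^2r^{m-2})$.
If $\eps$-charts $\Psi_n$ converge to $\Psi$, then $\limsup|L^{\Psi_n}(\varphi)-L^\Psi(\varphi)|\le C\eps^2r^{m-2}$.
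\end{lem}

\begin{proof}
Assume $r=1$.
Adding $V$ changes $h$ by $-DV-DV^{\mathsf T}+O(\eps^2)$ and moves points by $O(\eps)$.
The linearized curvature of $DV+DV^{\mathsf T}$ vanishes, which proves the first statement.
For the second, the functions $w_y$ converge uniformly, so their derivatives converge weakly.
By \eqref{eik}, applied for a dense set of $y$, any weak partial limit of $h_n$ differs from $h$ by $O(\eps^2)$.
\end{proof}

\section{Almost regular points}\label{sec:almost}

\subsection{Estimates at the smoothing scale}

Let $x_j,\Psi_j,\varphi_j,\eps_j$ be as in the proof of \ref{smoothing}, and put $L_j=L^{\Psi_j}(\varphi_j)$.
Let $T$ be a bounded, compactly supported field of contravariant 4-tensors.
Suppose $T_j$ is constant in the chart $\Psi_j$, and $|T-T_j|\le t$ on $\supp\varphi_j$ for a function $t$.
Then
\begin{equation}\label{micro}
\Bigl|\int\langle\Rm,T\rangle-\sum_j\langle L_j,T_j\rangle\Bigr|\le C\int(t+\omega_s|T|)\,\nu_s.
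\end{equation}
Indeed, split $h$ into the part coming from $\hat g$ and the part $g-\hat g$.
The first contributes $\int\varphi_j\Rm+O(\eps_j^2s^{m-2})$ to $L_j$.
The second is integrated against second derivatives of $\varphi_jT_j$.
Replacing them by covariant derivatives of $\hat g$, and the coordinate volume by that of $\hat g$, costs $O(\eps_j^2|T_j|s^{m-2})$.
After summation, $g-\hat g$ is paired with $\nabla^2\sum\varphi_jT_j$.
Since $\sum\varphi_j=1$, the latter is at most $C(t+\omega_s|T|)/s^2$.

Now let $\varphi\ge0$ be Lipschitz with compact support.
Denote by $N$ the $Cs$-neighborhood of its support, and assume that $\omega$ is small on $N$ at all scales up to $Cs$.
Put $\mathcal E=s\Lip\varphi\int_N\nu_s$.
By \ref{subadd} and \ref{lin}(b),
\begin{align*}
\int\varphi\nu_s&\le C\sum_j\varphi(x_j)\,\omega(x_j,s/2)\,s^{m-2}+C\mathcal E\\
&\le CC_\eta\Bigl(\sum_j\varphi(x_j)\Sc L_j+Ck^2\int\varphi\Bigr)+C\eta\int\varphi\nu_s+CC_\eta\mathcal E.
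\end{align*}
By \eqref{micro}, the sum in parentheses equals $\int\varphi\Sc+O(\mathcal E+\int\varphi\,\omega_s\nu_s)$.
First choose $\eta$ small, and then require $\omega_s$ to be small enough.
Absorbing the two terms with $\varphi\nu_s$ gives
\begin{equation}\label{harnack}
\int\varphi\nu_s\le C\int\varphi\Sc+Ck^2\int\varphi+Cs\Lip\varphi\int_N\nu_s.
\end{equation}

\subsection{Proof of the key lemma}

Assume $r=1$; take $\Psi$ and $f$ from \ref{chart}(a).
For $s\le c$, we have $\omega_s\le C\eps$ on $B(x,100)$.
By \ref{smoothing}(iii), $\hat\Psi$ is a smooth chart in which $\hat g$ differs from the Euclidean metric by a field $\hat h=O(\eps)$.
The Christoffel symbols in this chart are $\Gamma^a=-\Hess\hat\Psi^a$.
The curvature tensor is the linearized curvature of $\hat h$ plus a combination, with coefficients $\hat g_{ab}$, of the Kulkarni--Nomizu products of $\Gamma^a$ and $\Gamma^b$.
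By \ref{bochner}, this combination is bounded by $C\sigma_2(H)$.

Let $\varphi\ge0$ be a fixed smooth cutoff function of $\hat\Psi$, and let $B'\subset B(x,90)$ be a ball containing the unit neighborhood of its support.
Denote by $\hat L(\varphi)$ the linearized curvature of $\hat h$ tested on $\varphi$.
The first two inequalities of \ref{bochner} give, for the components in the chart,
\begin{equation}\label{macro}
\Bigl|\int\varphi\Rm-\hat L(\varphi)\Bigr|\le C\eps^2+C\eps\int\varphi\nu_s+C\eps s\int_{B'}\nu_s.
\end{equation}
Evidently, $|\hat L(\varphi)|\le C\eps$.
Take the trace, combine with \eqref{harnack}, and use $k^2\le\eps$.
For small $\eps$, we get
\[\int\varphi\nu_s\le C\eps+Cs\int_{B'}\nu_s.\]
Start with the trivial bound $\nu_s\le C\eps/s^2$.
One application of this inequality gives $\int_{B(x,30)}\nu_s\le C\eps/s$.
A second one gives $\int_{B(x,10)}\nu_s\le C\eps$. \qed

\subsection{Proof of Proposition \ref{local}}

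(a) Pass to the limit in \eqref{harnack}.
The last term disappears by the key lemma.

(b) Apply \eqref{micro} to $T=\varphi\cdot(X\wedge Y)\otimes(X\wedge Y)$, where $\varphi\ge0$ is Lipschitz and $X,Y$ are constant orthonormal vectors in the chart $\Psi$.
By \ref{chart}(b), in the chart $\Psi_j$ these fields are $C\eps$-close to constant ones.
So we can take $T_j$ of the same form, with $t\le C\eps\varphi+Cs\Lip\varphi$.
Apply \ref{lin}(a) to each $L_j$, and pass to the limit.

(c) Assume $r=1$.
Since $\nu(B(x,10))\le C\eps$, a $C\eps$-Lipschitz change of the chart that fixes the origin changes $\rr^\Psi(\varphi\circ\Psi)$ by $O(\eps^2)$.
By \ref{chart}(b) and \ref{stable}, we can therefore assume that $\Psi$ is the chart of \ref{chart}(a).

Inequality \eqref{macro} holds for any bump, with $|\varphi|$ replaced by a larger cutoff on the right side.
By the key lemma, that side is $O(\eps^2)$.
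Replacing $\hat g$ by $g$ in $\hat L$ costs $O(\int\omega_s)=O(s^2)$.
Replacing $\hat\Psi$ by $\Psi$ costs $O(\eps^2)$ in the limit, by \ref{stable}.
Finally, the components of $\Rm$ in the chart differ from those defining $\rr^\Psi$ by $O(\eps\nu_s)$.
This proves the first statement; the second is in \ref{stable}.

(d) By the key lemma, $\nu(A'')=0$, so we only need to consider $A'$.
Let $z\in A'\cap U^\delta$ and $\alpha=2\pi-\theta(z)$.
On $T_z$, consider the map to $\R^m$ that preserves the axis and the radial coordinate, and multiplies the polar angle $\vartheta$ by $2\pi/\theta(z)$.
It is a $C\alpha$-chart, in which $h=-\frac\alpha\pi\rho^2d\vartheta^2+O(\alpha^2)$; here $\rho$ is the radial coordinate.
Since $\int_0^\infty\rho\,\partial_\rho^2\varphi\,d\rho=\varphi|_{\rho=0}$, its linearized curvature is
\[\alpha\int_{\text{axis}}\varphi\cdot E+O(\alpha^2),\]
where $E$ is the tensor of unit curvature on the plane normal to the axis.

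For small $r$, there are $C\alpha$-charts $\Psi_r$ of scale $r$ at $z$.
After rotations, any partial limit of their blow-ups differs from the chart above by a $C\alpha$-Lipschitz map.
By (c) and \ref{stable}, for any bump $\varphi$ of scale $1$,
\[r^{2-m}\rr^{\Psi_r}\bigl(\varphi(\Psi_r/r)\bigr)=\alpha\int_{\text{axis}}\varphi\cdot E+O(\alpha^2)\]
for small $r$.
Also, $\nu(B(z,10r))\le C\alpha r^{m-2}$, and $u,v$ are linear in $\Psi_r$ up to $C(\eps'+\alpha)$-Lipschitz errors.

By \ref{density}, at almost every such $z$, the $\Hm$-density of $\s$ is $2\alpha+O(\alpha^2)$, and that of $\hat\q(u,v)$ is $\alpha\cdot Ju\cdot Jv+O(\alpha(\eps'+\alpha))$.
Since $|\s|\le C\nu$, the density of $\nu$ is at least $c\alpha$.
All three inequalities follow. \qed

\end{document}
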